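\documentclass[reqno,a4paper,12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{Im}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\newcommand\remend{\hfill$\blacksquare$}

\title{Tameness of Partial Balayage\\ on Analytic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Partial balayage on real analytic surfaces is studied as a function of parameters. For analytic families of data, with positive density on the coincidence set, it is proved that the coincidence sets and the potentials are definable in the o-minimal structure $\R_{\rm an,exp}$. No restriction is placed on the singularities of the free boundary.

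Several finiteness theorems follow. For instance, a Laplacian growth process which has left its initial boundary becomes singular at only finitely many times, and the harmonic balls of a compact analytic surface have uniformly bounded topology.
\end{abstract}

\tableofcontents

\section{Introduction}

Partial balayage levels a mass distribution down to a prescribed density, and the region which becomes saturated in the process is bounded by a free boundary. The same free boundary appears as the edge of a weighted equilibrium measure \cite{ST,HM}, as the boundary of a quadrature domain, and as the moving front in Laplacian growth (Hele-Shaw flow). B.~Gustafsson and J.~Roos \cite{GR} brought these aspects together on Riemannian manifolds, and their setting will be used here.

For a single configuration in two dimensions, with positive analytic density, the free boundary is well understood. M.~Sakai \cite{Sa91,Sa93} proved that it consists of analytic arcs and isolated points, with at worst cusps and tangencies. For smooth densities there is no such theorem, as D.~Schaeffer's examples show \cite{Sch}. However, the objects just mentioned come in families: the domain grows, the mass or the external field is tuned, the centre of a harmonic ball moves. Sakai's theorem does not say how often the picture can change. It leaves open, for example, whether holes can be enclosed and filled in infinitely often during a bounded interval of time.

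The results in this direction have mostly been of measure theoretic nature. R.~Monneau \cite{Mo} showed that planar free boundaries are smooth for almost every value of a monotone parameter. A.~Figalli, X.~Ros-Oton and J.~Serra \cite{FRS} estimated the Hausdorff dimension of the set of singular times for Hele-Shaw flow, and F.~Franceschini and W.~Zato\'n \cite{FZ} proved that, in the plane, this set is countable. This is the best previous result for general flows known to us. Finiteness is known in special situations. On surfaces of nonpositive curvature, simply connected and complete, the flow from a point never becomes singular (H.~Hedenmalm, S.~Shimorin \cite{HS}). For planar quadrature domains, which are algebraic, the connectivity is bounded in terms of the order (S.-Y.~Lee, N.~Makarov \cite{LM}). For equilibrium measures on the real line, the singular values of the mass are isolated (A.~Kuijlaars, K.~McLaughlin \cite{KM}).

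The purpose of this article is to prove a general finiteness principle in two dimensions. The main result, Theorem~\ref{thm:main}, says that when the data depend analytically on finitely many parameters, the whole family of solutions is definable in the o-minimal structure $\R_{\rm an,exp}$. The family therefore shares the usual finiteness properties of semialgebraic families.

One consequence is that Laplacian growth, in the plane or on any compact analytic surface, has only finitely many singular times once it has left its initial boundary (Theorem~\ref{thm:LG}). No genericity is assumed. In the setting of \cite{FZ}, ``countable'' can be replaced by ``locally finite'' (Corollary~\ref{cor:FZ}). Other consequences are a uniform bound for the topology of all harmonic balls of a surface (Theorem~\ref{thm:balls}), and the finiteness of the number of phases of a weighted equilibrium measure (Corollary~\ref{cor:plane}). The results are two-dimensional, and they require the density to be positive on the coincidence set. We do not know whether they hold without these restrictions.

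The paper is organized as follows. Section~\ref{sec:setting} contains background material and the statement of the main theorem. In Section~\ref{sec:curve} the free boundary is represented, uniformly in the parameters, by a complex curve with at most two sheets. In Section~\ref{sec:reduction} this curve is shown to satisfy a Fredholm equation, which confines all nearby free boundaries to finitely many finite-dimensional families.

This argument is not sufficient when the coincidence set contains a closed curve as a component, because an arbitrarily small perturbation may break such a curve into arbitrarily many pieces. The number of pieces is bounded in Section~\ref{sec:membranes}, by an induction in which o-minimality is itself the tool. Applications are given in Sections~\ref{sec:weighted} and~\ref{sec:LG}. Surfaces with boundary are treated in Section~\ref{sec:boundary}, and Section~\ref{sec:examples} has two examples which show the limits of the theorem.

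Several ideas are borrowed. The two-sheeted description of a single free boundary is in essence due to Sakai. That quadrature domains form finite-dimensional families, by way of the Schottky double, goes back to Gustafsson \cite{Gu}. The compactness argument in Section~\ref{sec:reduction} is modelled on A.~Douady's construction of spaces of compact subvarieties \cite{Do}. O-minimality for the linear Dirichlet problem has been studied by T.~Kaiser \cite{Ka}.

\subsection{Notations and conventions}

\begin{itemize}
\item $M$: a compact connected oriented surface with a real analytic metric. It is a Riemann surface, and all local coordinates $z=x+iy$ are holomorphic.
\item Absolutely continuous measures are identified with their densities with respect to the area form.
\item $\mathsf m(\mu)=\mu(M)/\vol(M)$.
\item $G(\cdot,\cdot)$: the Green's kernel of $M$. The potential $G^\mu=\int G(\cdot,\zeta)\,d\mu(\zeta)$ satisfies $-\Delta G^\mu=\mu-\mathsf m(\mu)$.
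\item $\mathcal E(\mu)=\int G^\mu\,d\mu$: the energy.
\item ${\rm Bal}(\sigma,0)$: partial balayage, as in \cite{GR}.
\item $\phi^*(\xi)=\overline{\phi(\bar\xi)}$.
\item $H^\infty(B)$: the bounded holomorphic functions on $B$, regarded as a real Banach space.
\item $T_a=\{p:(p,a)\in T\}$: a fibre of a subset $T$ of a product.
\end{itemize}

\section{Equilibrium measures and definable sets}\label{sec:setting}

\subsection{Analytic families}

\begin{definition}\label{def:eq}
Let $Q:M\to(-\infty,+\infty]$ be lower semicontinuous and not identically $+\infty$, and let $m\geq0$. A positive measure $\mu$ of mass $m$, with continuous potential, is the \emph{equilibrium measure} for $(Q,m)$ if the function
$$
u=Q+G^\mu-\ell,\qquad \ell=\min_M\,(Q+G^\mu),
$$
vanishes on $\supp\mu$. The \emph{coincidence set} is $K=\{u=0\}$, and we write $\Omega=M\setminus K$ and $I(\mu)=\mathcal E(\mu)+2\int Q\,d\mu$.
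\end{definition}

There is at most one such measure, since two of them satisfy $\mathcal E(\mu-\mu')=-\int u\,d\mu'-\int u'\,d\mu\leq0$. The connection to partial balayage is that $\mu=-{\rm Bal}(\sigma,0)$ when $Q=G^\sigma$ and $m=-\sigma(M)$, see \cite[Section~7]{GR}.

Now let the data depend on a parameter $\lambda$ in a compact subanalytic set $\Lambda\subset\R^k$. We assume that $Q_\lambda(z)$ is lower semicontinuous on $M\times\Lambda$, and that $m_\lambda\geq0$ is the restriction to $\Lambda$ of a real analytic function.

\begin{definition}\label{def:analytic}
The family is \emph{analytic at} $\lambda_0$ if the equilibrium measure exists for $\lambda=\lambda_0$, if $Q$ agrees with a real analytic function of $(z,\lambda)$ near $K_{\lambda_0}\times\{\lambda_0\}$, and if the density
$$
f_\lambda=\Delta Q_\lambda+\frac{m_\lambda}{\vol(M)}
$$
is positive on $K_{\lambda_0}$ for $\lambda=\lambda_0$.
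\end{definition}

In the case of partial balayage, $f=-\sigma$. Note that no analyticity is required away from the coincidence set. In local arguments we take $\lambda_0=0$, and ``small $\lambda$'' always refers to points of $\Lambda$.

\begin{lemma}\label{lem:stability}
Let the family be analytic at $0$. For small $\lambda$ the equilibrium measure exists, and $\mu_\lambda=f_\lambda\chi_{K_\lambda}$. As $\lambda\to0$ we have $G^{\mu_\lambda}\to G^{\mu_0}$ in $C^1(M)$ and $\ell_\lambda\to\ell_0$. Moreover, $K_\lambda$ eventually lies in any given neighbourhood of $K_0$ and contains any given compact subset of the interior of $K_0$.
\end{lemma}

\begin{proof}
Near $K_0$ we have $\Delta u_0=f_0-\mu_0$. Being continuous, nonnegative, and subharmonic where it is positive, $u_0$ is subharmonic there. Hence $\mu_0\leq f_0$. Choose a neighbourhood $N$ of $K_0$, a finite union of closed coordinate discs, on which $Q$ is analytic and $0<f_\lambda<A$ for some constant $A$ and all small $\lambda$.

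Let $\mu$ minimize $I_\lambda$ among the measures of mass $m_\lambda$ with $0\leq\mu\leq A\chi_N$. For $\lambda=0$ the only minimizer is $\mu_0$, because
$$
I_0(\mu)-I_0(\mu_0)=\mathcal E(\mu-\mu_0)+2\int u_0\,d\mu .
$$
Hence $\mu\to\mu_0$ weakly as $\lambda\to0$. The densities are bounded, so the potentials converge in $C^1$.

There is a constant $\ell$ such that, with $v=Q_\lambda+G^\mu-\ell$, we have $\mu=0$ where $v>0$ and $\mu=A$ where $v<0$, a.e.\ in $N$. If $m_\lambda=0$ we take $\ell=\min_NQ_\lambda$. Then $v\leq0$ somewhere in $N$. On the other hand, since $\mu_0<A$, the set $\{v<0\}$ cannot contain a fixed disc in $N$ as $\lambda\to0$. It follows that $\ell\to\ell_0$. By the semicontinuity of $Q$, we get $v>0$ outside any given neighbourhood of $K_0$ for small $\lambda$. Since $v$ is superharmonic where it is negative, $v\geq0$. So $\mu$ is the equilibrium measure, and $\mu=f_\lambda\chi_{K_\lambda}$ because $\Delta v=0$ a.e.\ on $\{v=0\}$.

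The last assertion follows from the standard nondegeneracy estimate: the maximum of $u_\lambda$ on a disc of radius $r$ in $N$, centred at a point of $\Omega_\lambda$, is at least a fixed multiple of $r^2$.
\end{proof}

Near $K_0$ we thus have the obstacle problem $u\geq0$, $\Delta u=f\chi_{\{u>0\}}$. Two classical facts about its free boundary will be used.

First, by L.~Caffarelli \cite{Ca}, each point of $\partial K_0$ has a coordinate, centred at that point, in which $r^{-2}u_0(rz)$ converges in $C^1_{\rm loc}$ as $r\to0$. The limit is either $\beta\max(y,0)^2$ or $\alpha x^2+\beta y^2$, where $\beta>0$ and $0\leq\alpha\leq\beta$. The point is called \emph{regular} in the first case and \emph{singular} in the second. The singular points form a closed set, and $K_0$ has density zero at each of them.

Second, by Sakai \cite{Sa93}, a singular point is either isolated among the singular points, or has a neighbourhood in which $K_0$ is a smooth analytic arc. The singular set therefore consists of finitely many \emph{isolated singular points} and finitely many closed analytic curves. These curves are components of $K_0$, and we call them \emph{membranes}.

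\subsection{Definable sets}

\emph{Definable} will mean definable in $\R_{\rm an,exp}$, with $M$ analytically embedded in a Euclidean space. The definable sets include all bounded subanalytic sets and the graph of the logarithm. They are closed under products, Boolean operations and projections, hence under all first order constructions, such as taking closures, minima or derivatives. We need the following results.

\begin{itemize}
\item[(D1)] A definable subset of $\R$ is a finite union of points and intervals. The fibres of a definable set have a bounded number of components, and a definable family of sets is topologically trivial over each set in some finite definable partition of the parameter space. The domain of a definable function can be partitioned into finitely many connected analytic manifolds, on each of which the function is analytic. See \cite{DM,Dr}.

\item[(D2)] A function is \emph{constructible} if it is a finite sum of finite products of globally subanalytic functions and logarithms of positive such functions. If $F(p,\zeta)$ is constructible, and integrable in $\zeta$ for every $p$, then $\int F(p,\zeta)\,d\zeta$ is constructible, and in particular definable. This is due to R.~Cluckers and D.~Miller \cite{CM}.

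\item[(D3)] Let $Z\subset M\times\mathcal A$ and $\mathcal A$ be bounded and subanalytic. There are finitely many bounded subanalytic sets $T\subset M\times\mathcal A$ such that, for each $a\in\mathcal A$, every union of components of $M\setminus Z_a$ equals one of the fibres $T_a$. This follows from cell decomposition \cite{Dr}, on taking for $T$ all unions of cells.
\end{itemize}

The kernel $G$ is analytic off the diagonal, and $G(z,\zeta)+\frac1{2\pi}\log|z-\zeta|$ is analytic in each chart. So $G$ is constructible. We also record a doubling property of a familiar kind.

\begin{lemma}\label{lem:doubling}
Let $\phi_\lambda$ be a definable family of holomorphic functions on a domain $U$, let $L\subset U$ be compact and let $B\subset U$ be a disc. Then $\max_L|\phi_\lambda|\leq C\sup_B|\phi_\lambda|$, with $C$ independent of $\lambda$.
\end{lemma}

\begin{proof}
By (D1) there is an integer $p$ such that every nonconstant $\phi_\lambda$ is $p$-valent. By Cartwright's theorem \cite[Chapter~2]{Ha}, a $p$-valent function $\sum a_jz^j$ in the unit disc is bounded on $|z|\leq r$ by $C(p)(1-r)^{-2p}\max_{j\leq p}|a_j|$. Apply this along finitely many chains of discs leading from $B$ to $L$.
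\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Assume that the family $(Q_\lambda,m_\lambda)$ is analytic at every point of $\Lambda$. Then the set
$$
\{(z,\lambda)\in M\times\Lambda: z\in K_\lambda\}
$$
and the functions $(z,\lambda)\mapsto G^{\mu_\lambda}(z)$ and $\lambda\mapsto I_\lambda(\mu_\lambda)$ are definable.
\end{theorem}

Since $\Lambda$ is compact, it is enough to prove the \emph{local statement}: if the family is analytic at $0$, then the conclusion holds over a neighbourhood of $0$ in $\Lambda$. This is done in the next three sections. The subscript $\lambda$ will often be omitted.

\section{The free boundary as a two-sheeted curve}\label{sec:curve}

In a coordinate disc or annulus, choose an analytic function $\psi$ with $\Delta\psi=1$ and set
\begin{equation}\label{h}
h=\partial_z\big(G^\mu-\mathsf m(\mu)\psi\big).
\end{equation}
This function is continuous, it is holomorphic in $\Omega$, and $h_\lambda\to h_0$ locally uniformly. Near $K_0$, put $q=Q+\mathsf m(\mu)\psi$ and write it as $q(z,\bar z)$, where $q(z,w)$ is holomorphic for $w$ close to $\bar z$. Then $u_z=q_z(z,\bar z)+h(z)$ and $q_{zw}(z,\bar z)>0$. By the implicit function theorem, the equation
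\begin{equation}\label{S}
q_z(z,S(z))+h(z)=0
\end{equation}
defines a \emph{Schwarz function} $S$ near $K_0$, for all small $\lambda$. It is continuous, it is holomorphic in $\Omega$, and
\begin{equation}\label{Sexp}
S=\bar z-\frac{u_z}{q_{zw}}+O(|u_z|^2).
\end{equation}
Moreover, $S=\bar z$ exactly where $\nabla u=0$. The function we shall work with is
$$
X=\tfrac12(z+S).
$$
It is holomorphic in $\Omega$ and equal to the real number $x$ on $K$.

At an isolated singular point, (\ref{Sexp}) and the blow-up give
\begin{equation}\label{Xsing}
X_0=\tfrac12(1+\kappa)z+o(|z|),\qquad \kappa=\frac{\beta-\alpha}{\beta+\alpha}\in[0,1].
\end{equation}
Here we use the sets
$$
B=\{|z|\leq r\},\qquad B'=\{|z|<r/4\},\qquad U=\{|\xi|<r/3\}.
$$
A membrane has a collar with a coordinate $z\in\C/\Z$ in which the membrane is $\{y=0\}$. In the collar $S_0$ is holomorphic, and $S_0=z$ on the membrane. So $X_0=z$, and we put $\kappa=1$ and
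$$
B=\{|y|\leq r\},\qquad B'=\{|y|<r/4\},\qquad U=\{|\im\xi|<r/3\}.
$$

We fix $r$ so small that the various sets $B$ are disjoint, that the collars meet $K_0$ only in their membranes, and that
\begin{equation}\label{close}
\big|X_\lambda-\tfrac12(1+\kappa)z\big|<r/100\quad\text{on } B
\end{equation}
for small $\lambda$. Then $X(B')\subset U$, while $X(\partial B)$ does not meet $U$. At an isolated singular point we also require that $X_0\neq0$ on $B\setminus\{0\}$.

\begin{lemma}\label{lem:singular}
For small $\lambda$, every nonreal $\xi\in U$ has exactly one preimage under $X$ in $B$. This preimage
$$
z(\xi)=\xi+iY(\xi)
$$
lies in $\Omega$ and is holomorphic in $\xi$. The functions
\begin{equation}\label{cD}
c=\tfrac12(Y+Y^*),\qquad D=\tfrac14(Y-Y^*)^2=(Y-c)^2
\end{equation}
extend holomorphically to $U$, are real on the real axis, and converge locally uniformly to $c_0$, $D_0$ as $\lambda\to0$. Every point of $\overline\Omega\cap B'$ is a limit of points $z(\xi)$, and
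\begin{equation}\label{curve}
(y-c(x))^2=D(x)\quad\text{on }\partial K\cap B'.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{close}), the map $X$ has degree one over each point of $U$. It cannot be equal to a constant $\xi\in U$ on a component of $\Omega\cap{\rm int}\,B$. Indeed, the boundary of that component would avoid $\partial B$, so it would lie in $K$, and hence on the vertical line $x=\xi$. This is impossible. So $X$ is an open map on $\Omega\cap B\cap X^{-1}(U)$. A nonreal value is attained only in $\Omega$, and by the argument principle it is attained exactly once.

The function $Y$ is bounded, so for almost every real $\xi$ the limits $z_\pm=z(\xi\pm i0)$ exist, and $X(z_\pm)=\xi$. If one of them lies in $\Omega$, then the openness of $X$ and the uniqueness of preimages show that $z_+=z_-$. In that case $Y$ and $Y^*$ both have the same limit from above as from below. Otherwise both points lie in $K$. Then $Y(\xi\pm i0)$ are real, so that $Y^*(\xi\pm i0)=Y(\xi\mp i0)$.

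In either case $c$ and $D$ have the same limits from the two sides. Being bounded, they extend holomorphically across the real axis, where they are real because $c^*=c$ and $D^*=D$. They converge off the real axis because $X_\lambda\to X_0$, and hence in all of $U$ by Vitali's theorem.

By openness, the points where $X$ is nonreal are dense in $\Omega\cap B'$. This gives the statement about limits. On passing to the limit in $(Y-c)^2=D$ at a point of $\partial K$, where $X=x$ and $Y=y$, we obtain (\ref{curve}).
\end{proof}

\begin{remark}\label{rem:Dnonzero}
At an isolated singular point, $D_0$ does not vanish identically. For if it did, then $Y_0=c_0$, and so $S_0=\bar z$ and $\nabla u_0=0$ along the graph $y=c_0(x)$. By (\ref{curve}) and the vanishing of the density, $K_0$ would coincide with this graph near the origin. All points of the graph would then be singular. \remend
\end{remark}

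At a regular point there is only one sheet.

\begin{lemma}\label{lem:regular}
Let the origin be a regular point of $\partial K_0$. For small $\lambda$ there is a holomorphic function $c=c^*$ on a fixed disc about $0$, converging to $c_0$, with the following properties. The map $z(\xi)=\xi+ic(\xi)$ is conformal. In a fixed neighbourhood of the origin, $\Omega$ is the image of $\{\im\xi>0\}$, and there $X(z(\xi))=\xi$. In particular the free boundary is the graph $y=c(x)$, and $X$, $S$, $h$ continue analytically across it to a fixed neighbourhood, where they converge as $\lambda\to0$.
\end{lemma}

\begin{proof}
Fix a small $\varepsilon>0$, and let $B$, $B'$, $U$ be discs as above. If first $r$ and then $\lambda$ are taken small, we have $|X-(x+i\max(y,0))|<\varepsilon r$ on $B$. By nondegeneracy we also have $B\cap\{y\leq-\varepsilon r\}\subset K$. So $X(\partial B)$ meets $U$ only in the real axis. The degree of $X$ is one over the upper half of $U$ and zero over the lower half.

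As before, $X$ is open on the part of $\Omega\cap B$ lying over $U$. Hence it takes only values with $\im\xi>0$ there, each of them exactly once, at a point $\xi+iY(\xi)$. The boundary values of this preimage lie in $K$, so $Y$ has real boundary values and extends by reflection to a function $c$ on $U$. Since $|c|\leq2\varepsilon r$, the map $\xi+ic(\xi)$ is conformal and close to the identity for $|\xi|<r/4$. The convergence follows as in the previous proof.
\end{proof}

\section{Reduction to finitely many parameters}\label{sec:reduction}

In this section we prove the local statement under the following hypothesis, which is void if $K_0$ has no membranes.
\begin{itemize}
\item[(H)] For each membrane, the number of sign changes of $D_\lambda$ on the real circle $\R/\Z$ is bounded for small $\lambda$.
\end{itemize}

\subsection{Branch points on a membrane}

Consider a membrane. Let $b_1,\dots,b_{2n}\in\R/\Z$ be the points where $D$ changes sign, with $n=0$ if $D\equiv0$, and set
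$$
p_b(\xi)=\prod_{j=1}^{2n}\big(e^{2\pi i\xi}-e^{2\pi ib_j}\big).
$$
Since the number of factors is even, $p_b$ has a single-valued square root in each half of $U$. The nonreal zeros of $D=(Y-c)^2$ have even order, so all zeros of $D/p_b$ have even order. The square root $(Y-c)/\sqrt{p_b}$ of $D/p_b$ is single-valued in the upper half of $U$, and therefore continues to all of $U$. Hence, for a suitable choice of signs of $\sqrt{p_b}$ in the two halves,
\begin{equation}\label{g}
Y=c+g\sqrt{p_b},\qquad g\text{ holomorphic in }U.
\end{equation}
For $\lambda=0$ we have $Y=c=0$, so that (\ref{g}) holds with $g=0$ for every $b$.

We collect the points $b_j$ of all the membranes into one vector $b$, which varies in a torus. Fix the numbers $n$, a point $b^0$ in the torus, and a choice of signs near $b^0$. Let $\mathcal S$ be the set of pairs $(\lambda,b)$, close to $(0,b^0)$, for which (\ref{g}) holds at every membrane. By (H) and the compactness of the torus, finitely many such sets $\mathcal S$ account for all small $\lambda$, however small the neighbourhoods of the points $(0,b^0)$ are chosen.

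\subsection{A Fredholm equation}

Let $W$ be the union of $\Omega_0$ and the set of regular points of $\partial K_0$. Each point of $W$ has a neighbourhood in which $h_\lambda$ is holomorphic for small $\lambda$ and converges to $h_0$. At regular points, $h_\lambda$ here means the continuation given by Lemma~\ref{lem:regular}.

For an isolated singular point let $U'=\{|\xi|<s\}$. Here $s\leq r/10$ is chosen, by Remark~\ref{rem:Dnonzero}, so that $D_0\neq0$ for $0<|\xi|\leq s$. For a membrane let $U'=\{|\im\xi|<s\}$ with $s=r/10$. Remove from $\overline{\Omega_0}$ all the open sets $B'\cap X_0^{-1}(U')$. What remains is a compact set $L\subset W$.

Cover $L$ by finitely many coordinate discs $B_i$. Each of them either has closure in $\Omega_0$, or is centred at a regular point and has closure in the neighbourhood given by Lemma~\ref{lem:regular}. Put
$$
E=\bigoplus_iH^\infty(B_i),\qquad \mathbf h_\lambda=(h_\lambda|_{B_i})_i\in E.
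$$

\begin{definition}
Let $\phi$ be a holomorphic function which depends on $(\lambda,b)\in\mathcal S$. We say that $\phi$ is \emph{determined} at a point if there are a disc $B''$ about that point and a real analytic map $\Phi(\mathbf h,\lambda,b)$, defined in a full neighbourhood of $(\mathbf h_0,0,b^0)$ and with values in $H^\infty(B'')$, such that
$$
\phi|_{B''}=\Phi(\mathbf h_\lambda,\lambda,b)
$$
for all $(\lambda,b)\in\mathcal S$ sufficiently close to $(0,b^0)$.
\end{definition}

The following operations are real analytic maps between spaces $H^\infty$, provided the discs are shrunk, and so they preserve the property of being determined:
\begin{itemize}
\item substitution into a holomorphic function which depends analytically on $(\lambda,b)$;
\item the passage from $\phi$ to $\phi^*$;
\item local inversion, at a point where the derivative is nonzero for $\lambda=0$.
\end{itemize}
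In particular the choices of coordinate and of $\psi$ in (\ref{h}) do not matter, and by (\ref{S}) it is the same thing for $h$, $S$ or $X$ to be determined.

Further, suppose that $\phi$ is holomorphic on a closed disc or annulus and is determined at each boundary point. Then it is determined at each interior point. To see this, cut the boundary into finitely many short arcs and use Cauchy's formula.

\begin{lemma}\label{lem:determined}
The function $h$ is determined at every point of $W$ and of the closed discs $\overline{B_i}$. At each singular point and membrane, $c$ and $D$ are determined throughout $U'$. At each regular point, $c$ is determined at $\xi=0$.
\end{lemma}

\begin{proof}
Trivially $h$ is determined at the points of $L$. Consider an isolated singular point or a membrane. Let $\xi_0\in\overline{U'}$, where $\xi_0\neq0$ in the first case and $\xi_0$ is nonreal in the second.

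If $\xi_0$ is nonreal, $Y$ is holomorphic near $\xi_0$. If $\xi_0$ is real, then $D_0(\xi_0)\neq0$, and so $Y=c\pm\sqrt D$ continues from either side to a fixed disc about $\xi_0$. In this case we consider both continuations. For $\lambda=0$ the point $z_0=\xi_0+iY_0(\xi_0)$ lies in $\overline{\Omega_0}$ and is not singular, so it belongs to $W$. The identity $X(\xi+iY(\xi))=\xi$ holds near $\xi_0$, by analytic continuation if $\xi_0$ is real. Thus $X$ and $\xi+iY$ are mutually inverse conformal maps, and
\begin{equation}\label{equiv}
Y\text{ is determined at }\xi_0\iff h\text{ is determined at }z_0.
\end{equation}

For $\xi_0\in\partial U'$ we have $z_0\in L$. Hence $Y$ and $Y^*$ are determined on $\partial U'$, and so are $c$ and $D$, by (\ref{cD}). At a membrane the same is true of $g=(Y-c)/\sqrt{p_b}$. By Cauchy's formula, $c$, $D$ and $g$ are determined throughout $U'$.

It follows that $Y$ is determined at all the points $\xi_0$ considered above. At an isolated singular point this is because $Y=c\pm\sqrt D$ and $D_0(\xi_0)\neq0$. At a membrane it is because of (\ref{g}). By Lemma~\ref{lem:singular}, every point of $W\setminus L$ is one of the corresponding points $z_0$. So (\ref{equiv}) shows that $h$ is determined on all of $W$.

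In a chart at a regular point, $c$ is therefore determined at the points with $\im\xi\geq0$, by inversion of $X$. Since $c=c^*$, it is determined at the points with $\im\xi<0$ as well. Inverting once more, we find that the continuation of $h$ is determined on the whole of $\overline{B_i}$.
\end{proof}

The lemma says that $h$, known on the open discs $B_i$, reproduces itself on slightly larger discs. Indeed, Cauchy's formula on circles just outside the $\partial B_i$ gives a real analytic map $F(\mathbf h,\lambda,b)$, with values in $E$, such that
\begin{equation}\label{fixed}
\mathbf h_\lambda=F(\mathbf h_\lambda,\lambda,b)\quad\text{for }(\lambda,b)\in\mathcal S\text{ close to }(0,b^0).
\end{equation}
The map $F$ factors through restriction from larger discs, and this restriction is a compact operator. So the derivative of $\mathbf h-F$ with respect to $\mathbf h$, at $(\mathbf h_0,0,b^0)$, is a Fredholm operator. Let $\Pi$ be a bounded projection onto its range. By the analytic implicit function theorem, the equation
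$$
\Pi\big(\mathbf h-F(\mathbf h,\lambda,b)\big)=0
$$
defines a \emph{finite-dimensional} real analytic manifold near $(\mathbf h_0,0,b^0)$. We parametrize a neighbourhood of this point in the manifold by a closed ball $\mathcal A$. By (\ref{fixed}), each $(\lambda,b)\in\mathcal S$ close to $(0,b^0)$ corresponds to a point $a\in\mathcal A$.

\subsection{Definability}

\begin{proposition}\label{prop:H}
If the family is analytic at $0$ and (H) holds, then the local statement is true.
\end{proposition}

\begin{proof}
Restrict to $\mathcal A$ the maps which determine $c$ and $D$, shrinking $\mathcal A$ if necessary, and take real parts. Near each point of $\partial K_0$ we obtain a real analytic equation
$$
y=c(x,a)\qquad\text{or}\qquad (y-c(x,a))^2=D(x,a).
$$
By Lemmas~\ref{lem:singular} and~\ref{lem:regular}, it is satisfied on $\partial K_\lambda$ whenever $a$ corresponds to $(\lambda,b)$. Choose finitely many closed boxes, in which these equations are defined and whose interiors cover $\partial K_0$. By Lemma~\ref{lem:stability} they cover $\partial K_\lambda$ for small $\lambda$. The solutions of the equations in the boxes form a compact subanalytic set $Z\subset M\times\mathcal A$. Its fibres $Z_a$ have area zero, and $\partial K_\lambda\subset Z_a$. Hence $K_\lambda\setminus Z_a$ is a union of components of $M\setminus Z_a$.

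Let $N$ be as in the proof of Lemma~\ref{lem:stability}. Applying (D3) for each of the finitely many sets $\mathcal S$, we get finitely many bounded subanalytic sets $T\subset N\times\mathcal A$ with the following property. For every small $\lambda$ there is a fibre $T_a\subset K_\lambda$ which differs from $K_\lambda$ by a null set.

For arbitrary $a$, let $\nu=f_\lambda\chi_{T_a}$. By (D2), the quantities
$$
\nu(M),\qquad G^\nu(z),\qquad \int Q_\lambda\,d\nu
$$
are definable functions of $(z,a,\lambda)$. Therefore the following condition on $(a,\lambda)$ is definable:
\begin{equation}\label{condition}
\nu(M)=m_\lambda,\qquad Q_\lambda+G^\nu=\min_N\,(Q_\lambda+G^\nu)\ \text{ on }T_a .
\end{equation}
We have just seen that for each small $\lambda$ it holds for some $T$ and $a$. Whenever it holds, $\nu=\mu_\lambda$, by the uniqueness argument after Definition~\ref{def:eq}, applied on $N$.

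Thus the graph of $G^{\mu_\lambda}(z)$ is a finite union of projections of definable sets, and the same is true for $\int Q_\lambda\,d\mu_\lambda$. Finally, $\ell_\lambda$ is the minimum of $Q_\lambda+G^{\mu_\lambda}$ over $N$, the set $K_\lambda$ is where this minimum is attained, and $I_\lambda(\mu_\lambda)=\ell_\lambda m_\lambda+\int Q_\lambda\,d\mu_\lambda$.
\end{proof}

\section{Holes along a membrane}\label{sec:membranes}

It remains to verify (H). This cannot be done by compactness, since $D_0\equiv0$ at a membrane (see also Example~\ref{ex:many}). We shall instead compare $\mu$ with the measure obtained by removing the obstacle near the membrane. That problem has one membrane less, so its solution is definable by induction, and Lemma~\ref{lem:doubling} becomes available.

\begin{lemma}\label{lem:H}
Assume that the local statement is true for all families whose coincidence set at $\lambda=0$ has fewer membranes than $K_0$. Then (H) holds.
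\end{lemma}

\begin{proof}
Let $\Gamma$ be a membrane, with collar $B$. Put $s=r/10$, and write $\|\phi\|_s$ for the maximum of $|\phi|$ on the two circles $|\im\xi|=s$. Let
$$
e=\tfrac12(Y-Y^*),\qquad \varepsilon=\mu(B),
$$
so that $e^2=D$. For small $\lambda$ we have $K\cap B\subset B'$. By (\ref{curve}), this set lies between the graphs $y=c(x)\pm\sqrt{|D(x)|}$. The maximum principle for $D$ then gives
\begin{equation}\label{mass}
\varepsilon\leq C\|e\|_s .
\end{equation}
Here and below $C$ denotes constants which are independent of $\lambda$.

We next construct a measure $\tilde\mu=\tilde\mu_\lambda$, which vanishes near $B$, has a definable potential, and satisfies
\begin{equation}\label{variation}
|\mu-\tilde\mu|(M)\leq2\varepsilon .
\end{equation}
If $K_0=\Gamma$, then $\tilde\mu=0$ will do. Otherwise, replace $Q$ by $+\infty$ in the interior of $B$, and keep the mass $m_\lambda$. The new family is analytic at $0$, with the same measure $\mu_0$ and with coincidence set $K_0\setminus\Gamma$. Let $\tilde\mu$ be its equilibrium measure, which exists by Lemma~\ref{lem:stability}. Its potential is definable by assumption.

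To prove (\ref{variation}) we may assume that $m_\lambda>0$. The function
$$
w=(G^\mu-\ell)-(G^{\tilde\mu}-\tilde\ell)
$$
is continuous, and it is superharmonic off $\supp\tilde\mu$. On $\supp\tilde\mu$ it equals $u$, which is nonnegative. Hence $w\geq0$ everywhere. Outside $B$ we have $w=u-\tilde u$, so it follows that $K\setminus B\subset\tilde K$. By Lemma~\ref{lem:stability} this means that $\mu|_{M\setminus B}\leq\tilde\mu$. The two measures $\mu$ and $\tilde\mu$ have the same mass, and (\ref{variation}) follows.

In the collar, define $\tilde h$ from $\tilde\mu$ by (\ref{h}). Then define $\tilde S$ by (\ref{S}), with the same $q$ as before, and put $\tilde X=\frac12(z+\tilde S)$. These functions are holomorphic in the whole collar, and $\tilde X\to z$ as $\lambda\to0$. So $\tilde X$ has an inverse $\xi+i\tilde Y(\xi)$ on $U$, and
$$
\tilde e=\tfrac12(\tilde Y-\tilde Y^*)
$$
is a definable family of holomorphic functions on $U$. By Lemma~\ref{lem:doubling} and the maximum principle,
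\begin{equation}\label{etilde}
\|\tilde e\|_{2s}\leq C\|\tilde e\|_s .
\end{equation}

On any fixed compact subset of $B\setminus\Gamma$, (\ref{variation}) gives $|h-\tilde h|\leq C\varepsilon$ for small $\lambda$. Hence $|X-\tilde X|\leq C\varepsilon$ there. Both maps are close to the identity, so the same estimate holds for their inverses, and
$$
\|e-\tilde e\|_s+\|e-\tilde e\|_{2s}\leq C\varepsilon .
$$
Combining this with (\ref{etilde}) and (\ref{mass}) we get
$$
\|e\|_{2s}\leq C\|\tilde e\|_s+C\varepsilon\leq C\|e\|_s+C\varepsilon\leq C\|e\|_s .
$$
In other words, $\|D\|_{2s}\leq C\|D\|_s$. The functions $D/\|D\|_s$, for $D\not\equiv0$, therefore form a normal family in $|\im\xi|<2s$, and none of its limits vanishes identically. By Hurwitz' theorem they have a bounded number of real zeros.
\end{proof}

Proposition~\ref{prop:H} and Lemma~\ref{lem:H} give the local statement, by induction on the number of membranes. This completes the proof of Theorem~\ref{thm:main}.

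\section{Weighted equilibrium distributions}\label{sec:weighted}

The sets which are naturally attached to $K_\lambda$ also form definable families. The support of $\mu_\lambda$ is the closure of the interior of $K_\lambda$. A point of $\partial K_\lambda$ is regular if and only if there is $\delta>0$ such that, for all small $r$, the set $K_\lambda$ contains a disc of radius $\delta r$ within distance $r$ of the point. This is a first order condition. So (D1) gives the following.

\begin{corollary}\label{cor:finite}
Under the assumptions of Theorem~\ref{thm:main}:
\begin{itemize}
\item[(i)] The set of singular points $(z,\lambda)$ is definable.
\item[(ii)] The numbers of components of $K_\lambda$, of $\supp\mu_\lambda$ and of their complements are bounded on $\Lambda$. So are the numbers of isolated singular points and of membranes.
\item[(iii)] $\Lambda$ is a finite disjoint union of connected analytic manifolds. On each of them the topological type of $(M,K_\lambda,\supp\mu_\lambda)$ is constant and the energy $I_\lambda(\mu_\lambda)$ is analytic.
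\end{itemize}
\end{corollary}

The classical theory in the plane \cite{ST,HM} is covered as well. We use the logarithmic kernel $-\frac1{2\pi}\log|z-\zeta|$.

\begin{corollary}\label{cor:plane}
Let $Q$ be real analytic on $\C$, with $\Delta Q>0$ and $Q(z)/\log|z|\to\infty$ as $z\to\infty$. Then any compact interval of masses $[0,m_1]$ is divided by finitely many points into open intervals, on each of which the support of the equilibrium measure has constant topological type and the energy is an analytic function of the mass.
\end{corollary}

\begin{proof}
On the round sphere, the Green's kernel is
$$
G(z,\zeta)=-\frac1{4\pi}\log\frac{|z-\zeta|^2}{(1+|z|^2)(1+|\zeta|^2)}+\text{constant}.
$$
So the planar equilibrium measure of mass $m$, which has bounded density \cite{HM}, is the equilibrium measure on the sphere for the field $Q-\frac m{4\pi}\log(1+|z|^2)$, taken to be $+\infty$ at infinity. The two energies differ by a constant multiple of $m^2$. The family is analytic at every $m\geq0$, and Corollary~\ref{cor:finite} applies.
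\end{proof}

\section{Laplacian growth and harmonic balls}\label{sec:LG}

Let $a\in M$, and let the initial set $\omega$ be either a domain containing $a$ or the empty set. Laplacian growth from $a$ is given in weak form by partial balayage of
$$
\sigma_t=t\delta_a+\chi_\omega-1,\qquad 0<t<T=\vol(M\setminus\omega),
$$
see \cite[Section~9]{GR}. In our notation $Q_t=G^{\sigma_t}$ and $m_t=T-t$, and the growing domain is $\Omega_t=\{u_t>0\}$. The value $t=T$, for which $\mu=0$, may be included. The same process is defined in the Euclidean plane, with $\omega$ bounded and $T=\infty$. We call $t$ a \emph{singular time} if $\partial\Omega_t$ has a singular point.

By the maximum principle, $\Omega_t$ is connected and contains $\omega$, and
\begin{equation}\label{monotone}
u_{t+s}-u_t\geq s\,g_t\quad\text{in }\Omega_t\qquad(s>0),
\end{equation}
where $g_t>0$ is the Dirichlet Green's function of $\Omega_t$ with pole at $a$.

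\begin{theorem}\label{thm:LG}
Consider Laplacian growth on a compact analytic surface or in the Euclidean plane, and assume that $\overline\omega\subset\Omega_{t_0}$ for some $t_0>0$. Then there are only finitely many singular times $t\geq t_0$. Between these times, $\partial\Omega_t$ consists of a fixed number of disjoint analytic Jordan curves.
\end{theorem}

\begin{remark}
The assumption says only that no part of the initial boundary is still at rest at time $t_0$. It holds for every $t_0>0$ if $\omega$ is empty. By the Hopf lemma, the same is true if $\partial\omega$ is of class $C^2$. \remend
\end{remark}

\begin{proof}
Let first $M$ be compact. For $t_0\leq t\leq T$, the set $K_t$ does not meet $\overline\omega\cup\{a\}$. Outside the latter set, $Q_t$ is jointly analytic and $f=1$. So Theorem~\ref{thm:main} applies with $\Lambda=[t_0,T]$. By Corollary~\ref{cor:finite} and (D1), the singular times form a finite union of points and intervals.

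Intervals are excluded by the following known result \cite[Theorem~1.2]{FZ}, which refines \cite{Mo}. Let $u^t\geq0$ solve $\Delta u=f\chi_{\{u>0\}}$ in a planar disc $B$, with $f>0$ smooth and independent of $t$. Suppose that for every $t$ and every compact subset of $\partial B\cap\{u^t>0\}$ there is $c>0$ such that $u^{t+s}-u^t\geq cs$ on that subset for $s>0$. Then the set of singular times has Hausdorff dimension zero. By (\ref{monotone}), this result applies in coordinate discs which cover $K_{t_0}$. So the singular times are finite in number. The last statement of the theorem follows from Lemma~\ref{lem:regular}.

In the plane, $\partial\Omega_t$ is regular outside the closed convex hull of $\omega\cup\{a\}$, see \cite{GS}. Since $\Omega_t$ contains the disc of area $t$ about $a$, there are no singular times beyond some $t_1$. Up to time $t_1$ the flow stays in a bounded set, and it may be regarded as taking place on a large flat torus.
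\end{proof}

When $\omega$ is empty, $M\setminus\supp\mu_t$ is the \emph{harmonic ball} with centre $a$ and area $t$, see \cite[Section~10]{GR}. Here the centre can be treated as one more parameter.

\begin{theorem}\label{thm:balls}
For every compact analytic surface $M$ there is a number $N(M)$ with the following properties. The harmonic balls of $M$, of all centres and areas, have at most $N(M)$ different topological types. For each centre, the flow starting from the empty set has at most $N(M)$ singular times.
\end{theorem}

\begin{proof}
In a coordinate centred at $a$ and normalized by the metric, $t^{-1}u_t(\sqrt t\,z)$ converges as $t\to0$ to the solution for the Euclidean disc of area one. This follows by comparison with the explicit solutions for constant densities. The convergence is uniform in $a$, and it holds in $C^1$ away from the origin. The proof of Lemma~\ref{lem:regular} uses only such convergence. So there is $t_0>0$ such that all harmonic balls of area at most $t_0$ are discs with regular boundary.

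For $(a,t)\in\Lambda=M\times[t_0,\vol(M)]$, the family $Q=tG(\cdot,a)$, $m=\vol(M)-t$ is analytic. Corollary~\ref{cor:finite} gives the first assertion. The sets of singular times form a definable family, parametrized by $a$, and they are finite by Theorem~\ref{thm:LG}. By (D1) their cardinality is bounded.
\end{proof}

\section{Remarks on surfaces with boundary}\label{sec:boundary}

The classical obstacle problem has Dirichlet data instead of a prescribed mass. Let $M$ now be a compact Riemann surface with nonempty boundary, with a conformal metric which is analytic in the interior, and let $G$ be its Dirichlet Green's function. The equilibrium measure is defined by requiring that $u=Q+G^\mu$ be nonnegative and vanish on $\supp\mu$. In Definition~\ref{def:analytic} we take $f=\Delta Q$, and we require that $K_{\lambda_0}$ does not meet $\partial M$.

\begin{theorem}\label{thm:boundary}
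With these definitions, Theorem~\ref{thm:main} and Corollary~\ref{cor:finite} remain true, the potential being definable on each compact subanalytic subset of the interior of $M$.
\end{theorem}

\begin{proof}
Drop all mass constraints, and set $\ell=0$ and $\mathsf m=0$ throughout. The second condition in (\ref{condition}) becomes $Q_\lambda+G^\nu\geq0$ on $N$, with equality on $T_a$. Only two other changes are needed.

In Section~\ref{sec:reduction}, the points of $\partial M$ are included in $W$. The potential $G^\mu$ vanishes on $\partial M$. So in a coordinate in which $\partial M$ is the real axis, $h$ continues across it by the rule $h=-h^*$. Some of the discs $B_i$ are centred on $\partial M$, and $h$ is determined on their closures by this reflection.

In Section~\ref{sec:membranes}, $\tilde\mu$ is always taken to be the equilibrium measure for the modified field. As before, $G^\mu\geq G^{\tilde\mu}$, and hence the measure $\tilde\mu-\mu|_{M\setminus B}$ is positive. Its potential is at most that of $\mu|_B$. On integrating against the capacitary measure of a compact set whose interior contains both supports, we see that its mass is at most $\varepsilon$. So (\ref{variation}) holds.
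\end{proof}

The following is the model of Hele-Shaw flow for which countability was proved in \cite{FZ}.

\begin{corollary}\label{cor:FZ}
Let $O\subset\R^2$ be a bounded open set with Lipschitz boundary. For $t>0$ let $u_t\geq0$ be the solution, with bounded support, of
$$
\Delta u_t=\chi_{\{u_t>0\}}\ \text{ in }\R^2\setminus\overline O,\qquad u_t=t\ \text{ on }\partial O .
$$
Then every compact subinterval of $(0,\infty)$ contains only finitely many singular times.
\end{corollary}

\begin{proof}
For bounded $t$ we may replace the plane by a large flat torus. Each component of the complement of $\overline O$ is then conformally equivalent to the interior of a compact Riemann surface with boundary. Theorem~\ref{thm:boundary} applies with $Q_t=t+v$, where $\Delta v=1$ and $v=0$ on $\partial O$. So the singular times in a compact interval form a definable set. This set is countable by \cite{FZ}, and hence finite.
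\end{proof}

\section{Examples}\label{sec:examples}

Schaeffer's examples \cite{Sch} show that smooth data are not enough, even for a single value of the parameter. The two examples below, both in the setting of Section~\ref{sec:boundary}, concern the other features of the main theorem.

\begin{example}
The logarithm cannot be avoided. In the unit disc, consider $\Delta u=\chi_{\{u>0\}}$ with constant boundary value $\lambda\in(0,1/4)$. The coincidence set is a disc of some radius $\rho$, and
$$
u=\frac{|z|^2-\rho^2}4-\frac{\rho^2}2\log\frac{|z|}\rho\quad(|z|\geq\rho),\qquad
\frac14-\lambda=\frac{\rho^2}4+\frac{\rho^2}2\log\frac1\rho .
$$
The family is analytic at $\lambda=1/4$, where the hole closes. However, $\rho$ is not asymptotic to a multiple of any power of $1/4-\lambda$. So the family of coincidence sets is not subanalytic.
\end{example}

\begin{example}\label{ex:many}
It is essential that there are only finitely many parameters. On the flat cylinder $(\R/2\pi\Z)\times[-1,1]$, let
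$$
Q=\frac{y^2}2+\varepsilon\cos nx\,\frac{\cosh ny}{\cosh n},\qquad 0\leq\varepsilon<\frac12 .
$$
For $\varepsilon=0$ the coincidence set is the membrane $y=0$. For $\varepsilon>0$ the function $Q$ takes negative values, so $K$ is not empty. Since $u\geq Q$, the set $K$ avoids the lines $x=2\pi j/n$. It is also invariant under translation by $2\pi/n$, and so it has at least $n$ components.

Now $\varepsilon$ may be taken arbitrarily small, depending on $n$. Thus the number of components is unbounded in every neighbourhood of $y^2/2$, in any analytic norm. By Theorem~\ref{thm:boundary}, it is nevertheless bounded along every finite-dimensional analytic family, near $y^2/2$.
\end{example}

\end{document}
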